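\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\cs}{{\mathcal S}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cw}{{\mathcal W}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cy}{{\mathcal Y}}
\newcommand{\cz}{{\mathcal Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Db}{\mathsf{D}^{\rm b}}
\newcommand{\coh}{\operatorname{\mathsf{coh}}}
\newcommand{\thick}{\operatorname{\mathsf{thick}}}
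\newcommand{\Ku}{\mathsf{Ku}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\chern}{\operatorname{ch}}
\newcommand{\sExt}{\mathcal{E}xt}

\begin{document}

\title[Bounded t-structures on Kuznetsov components]{Bounded t-structures on Verdier quotients and\\
Kuznetsov components of Fano manifolds\\ of index at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Verdier quotient has a bounded t-structure whenever its kernel is generated by a semibrick in a noetherian heart.
We deduce that the Kuznetsov component of every complex Fano manifold of index at most three, in any dimension, has a bounded t-structure, and hence so does that of every Fano manifold of dimension at most four.
\end{abstract}
\maketitle

\section{Introduction}
Bounded t-structures allow one to study a triangulated category through an abelian category, and the construction of a stability condition usually starts from one. They can be glued along a semi-orthogonal decomposition into admissible subcategories \cite{BBD}. The opposite direction is much harder, since a t-structure on the whole category rarely restricts to a component.

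A prominent case of this difficulty comes from Fano manifolds. Let $X$ be a complex Fano manifold with $\omega_X\simeq\co_X(-a)$ for an ample line bundle $\co_X(1)$. The largest possible $a$ is the \emph{index} of $X$. By Kodaira vanishing, $\co_X,\ldots,\co_X(a-1)$ is an exceptional collection. Its orthogonal complement
\[\Ku(X):=\langle\co_X,\ldots,\co_X(a-1)\rangle^\perp\subset\Db(X)\]
is the \emph{Kuznetsov component}. We are concerned with the problem whether $\Ku(X)$ always has a bounded t-structure.

Hearts, and also stability conditions, have been constructed on Kuznetsov components and their refinements for particular families. These include cubic threefolds \cite{BMMS}, Fano threefolds of Picard rank one and cubic fourfolds \cite{BLMS}, Gushel--Mukai varieties \cite{PPZ} and cubic fivefolds \cite{Liu}; see \cite{PS} for a survey. The main tool is the criterion of Bayer, Lahoz, Macr\`i and Stellari \cite{BLMS}, which asks for a heart containing both $E$ and $E\otimes\omega_X[\dim X-1]$ for each member $E$ of the exceptional collection. In dimension greater than three, it has been applied after special geometry, such as a conic fibration, has reduced the dimension. Stability conditions on $\Db(X)$ itself exist in general by Li \cite{Li}, but this does not by itself give a heart in $\Ku(X)$.

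We replace this criterion by one in which neither the Serre functor nor the dimension appears (Theorem~\ref{quotient}). It has the following consequences.
\begin{itemize}
\item The category $\Ku(X)$ has a bounded t-structure whenever $a\le3$, for any dimension and any Picard rank. In particular, the problem has a positive answer for all Fano manifolds of dimension at most four (Theorem~\ref{fano}).
\item The graded singularity category of a Gorenstein cone over a smooth projective variety has a bounded t-structure if its Gorenstein parameter is $1$, $2$ or $3$ (Corollary~\ref{cone}).
\item The orthogonal complement of an exceptional collection of semistable bundles has a bounded t-structure if all non-zero morphisms between distinct members cross one fixed slope (Corollary~\ref{bundles}).
\end{itemize}
To our knowledge, the first statement was known only for particular families. Its proof for $a\le3$ uses no classification of Fano manifolds beyond the characterization of projective space, and its main geometric inputs are the Bogomolov inequality and Kodaira vanishing.

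We do not solve the problem in full: for index at least four in dimension at least five it is left open. Nor do we construct stability conditions.

\subsection{Preliminaries}
All categories are essentially small, and subcategories are full and closed under isomorphisms. For subcategories $\cx,\cy$ of a triangulated category $\ct$, the subcategory $\cx*\cy$ consists of the middle terms of triangles $X\to E\to Y\to X[1]$ with $X\in\cx$ and $Y\in\cy$. The right and left $\Hom$-orthogonals of $\cx$ are denoted by $\cx^\perp$ and ${}^\perp\cx$. A thick subcategory $\cs$ is \emph{admissible} if $\ct=\cs*\cs^\perp={}^\perp\cs*\cs$. In this case $\cs^\perp\simeq\ct/\cs$.

By a \emph{heart} in $\ct$ we mean the heart $\ch$ of a bounded t-structure, and $H^i$ denotes the corresponding cohomology functors. If $(\cp,\cf)$ is a torsion pair in $\ch$, then the \emph{tilt}
\[\ch^\sharp:=\{E\in\ct\mid H^0E\in\cp,\ H^{-1}E\in\cf,\ H^iE=0\text{ for }i\neq0,-1\}\]
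is again a heart \cite{HRS}. If $\ch$ is noetherian, then every subcategory $\cp\subset\ch$ which contains $0$ and is closed under quotients and extensions is a torsion class, since every object has a largest subobject in $\cp$.

A set $\cl$ of objects of $\ch$ is a \emph{semibrick} if the endomorphism ring of each member is a division ring and there are no non-zero morphisms between distinct members.

\subsection{Main results}
We first work under the following assumptions.
\begin{itemize}
\item[(H0)] $\ct$ is a triangulated category and $\ch$ is a noetherian heart in $\ct$.
\item[(H1)] $\cl$ is a semibrick in $\ch$ and $\cs=\thick\cl$.
\end{itemize}
Let $\cp$ be the smallest subcategory of $\ch$ which contains $\cl$ and $0$ and is closed under quotients and extensions. It is a torsion class by (H0). Let $\ch^\sharp$ be the corresponding tilt.

\begin{theorem}\label{quotient}
Assume {\rm(H0)} and {\rm(H1)}.
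\begin{itemize}
\item[(a)] Every member of $\cl$ is a simple object of $\ch^\sharp$.
\item[(b)] The category $\ct/\cs$ has a bounded t-structure such that the quotient functor is t-exact with respect to $\ch^\sharp$.
\item[(c)] If $\cs$ is admissible, then the quotient functor restricts to an equivalence from
\[\{E\in\ch^\sharp\mid\Hom_\ct(L,E)=0=\Hom_\ct(E,L)\text{ for all }L\in\cl\}\]
to the heart of $\ct/\cs$.
\end{itemize}
\end{theorem}

To apply this to line bundles, we have to shift them so that the morphisms between them disappear, and then find a noetherian heart containing the shifts. We consider the following setting.
\begin{itemize}
\item[(X0)] $X$ is a smooth connected complex projective variety of dimension $n\ge1$, and $\co(1)$ is an ample line bundle on $X$ with first Chern class $H$.
\end{itemize}
The \emph{slope} of a sheaf $E$ of positive rank is $\mu(E)=(H^{n-1}\cdot\chern_1E)/(H^n\cdot\chern_0E)$, and semistability always refers to $\mu$.

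\begin{theorem}\label{hearts}
Assume {\rm(X0)}.
\begin{itemize}
\item[(a)] For each $\beta\in\Q$, there is a noetherian heart $\cb_\beta$ in $\Db(X)$ such that a semistable torsion-free sheaf $E$ satisfies $E\in\cb_\beta$ if $\mu(E)>\beta$, and $E[1]\in\cb_\beta$ if $\mu(E)\le\beta$.
\item[(b)] If $n\ge3$, there is a noetherian heart $\cc$ in $\Db(X)$ containing $\co(1)$, $\co[1]$ and $\co(-1)[2]$.
\end{itemize}
\end{theorem}

Together, the two theorems give the following statement, in which the line bundles need not be exceptional.

\begin{corollary}\label{three}
Assume {\rm(X0)}, and let $1\le a\le\min\{3,n\}$. Then the category
\[\Db(X)/\thick\{\co,\ldots,\co(a-1)\}\]
has a bounded t-structure.
\end{corollary}

\begin{proof}
Put $L_i:=\co(1-i)[i]$ for $0\le i<a$. By Theorem~\ref{hearts}, these objects lie in the noetherian heart $\cb_0$ if $a\le2$, and in $\cc$ if $a=3$. We have
\[\Hom(L_i,L_j)=H^{j-i}(X,\co(i-j)).\]
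This is $\C$ for $j=i$ and zero for $j<i$. For $j>i$ it is zero by Kodaira vanishing, since $j-i<a\le n$. Thus the $L_i$ form a semibrick. The assertion follows from Theorem~\ref{quotient}(b) after tensoring with $\co(a-2)$.
\end{proof}

The applications are derived in Section~\ref{s:applications}, and Theorems~\ref{quotient} and~\ref{hearts} are proved in Section~\ref{s:proofs}.

The individual ingredients have close precedents, and our contribution is their combination. The relation between semibricks and simple objects of tilted hearts in Theorem~\ref{quotient}(a) is familiar for module categories \cite{Asai,BCZ,AHL}. The descent of a t-structure along a Serre subcategory of its heart is standard; see for example \cite{AGH}. Theorem~\ref{quotient}(c) uses a theorem of Iyama and Yang \cite{IY}. The hearts in Theorem~\ref{hearts} are the first and second tilts of $\coh X$ introduced in \cite{Bridgeland,BMT}. Their noetherian property and the position of line bundles in them belong to the theory of weak stability conditions \cite{BMT,PT,BLMS,BLMNPS}. We include direct proofs, valid in every dimension, of exactly what we need.

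\section{Applications of main results}\label{s:applications}

\subsection{Kuznetsov components of Fano manifolds}

We use two classical facts. If $X$ is a Fano manifold of dimension $n$ with $\omega_X\simeq\co(-a)$, then $a\le n+1$; moreover $(X,\co(1))$ is a projective space if $a=n+1$ and a quadric if $a=n$, each with its hyperplane bundle \cite{KO}. For these two varieties, $\Ku(X)$ is respectively zero and generated by one or two mutually orthogonal exceptional objects \cite{Kapranov}.

\begin{theorem}\label{fano}
Let $X$ be a complex Fano manifold with $\omega_X\simeq\co(-a)$ for an ample line bundle $\co(1)$. If $a\le3$ or $\dim X\le4$, then $\Ku(X)$ has a bounded t-structure.
\end{theorem}

\begin{proof}
Put $n=\dim X$. The subcategory $\cs=\thick\{\co,\ldots,\co(a-1)\}$ is generated by an exceptional collection, so it is admissible and $\Ku(X)\simeq\Db(X)/\cs$. If $a\le\min\{3,n\}$, we apply Corollary~\ref{three}. In the remaining cases we have $a=n+1$ or $a=n=4$. Then $\Ku(X)$ is zero or equivalent to $\Db(\C)\times\Db(\C)$, and the assertion is clear.
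\end{proof}

For $a\le\min\{3,n\}$, Theorem~\ref{quotient}(c) describes the heart as an explicit full subcategory of $\Db(X)$.

\subsection{Graded singularity categories}

For a graded noetherian ring $R$, the \emph{graded singularity category} $\mathsf{D}_{\rm sg}^{\Z}(R)$ is the quotient of the bounded derived category of finitely generated graded modules by the perfect complexes.

\begin{corollary}\label{cone}
Assume {\rm(X0)}, and suppose that $R=\bigoplus_{i\ge0}H^0(X,\co(i))$ is Gorenstein with canonical module $R(-a)$, where $1\le a\le3$. Then $\mathsf{D}_{\rm sg}^{\Z}(R)$ has a bounded t-structure.
\end{corollary}

\begin{proof}
We have $\omega_X\simeq\co(-a)$. Since $a>0$, Orlov's theorem \cite[Theorem 2.5]{Orlov} gives a semi-orthogonal decomposition of $\Db(X)$ into $a$ consecutive powers of $\co(1)$ and a copy of $\mathsf{D}_{\rm sg}^{\Z}(R)$. Thus $\mathsf{D}_{\rm sg}^{\Z}(R)\simeq\Ku(X)$, and Theorem~\ref{fano} applies.
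\end{proof}

\subsection{Exceptional collections of vector bundles}

One often refines $\Ku(X)$ by removing bundles of higher rank as well, for example a pair $(\mathcal{U},\co)$ on a Fano manifold of index one. The next result covers such a pair whenever $\mathcal{U}$ is semistable of negative slope.

\begin{corollary}\label{bundles}
Assume {\rm(X0)}. Let $E_1,\ldots,E_m$ be an exceptional collection of semistable vector bundles, and let $0\le s\le m$. Suppose that
\begin{itemize}
\item[(i)] $\mu(E_i)<\mu(E_j)$ for $i\le s<j$;
\item[(ii)] $\Hom(E_i,E_j)=0$ for $i<j\le s$ and for $s<i<j$.
\end{itemize}
Then $\langle E_1,\ldots,E_m\rangle^\perp$ has a bounded t-structure.
\end{corollary}

\begin{proof}
By (i) and Theorem~\ref{hearts}(a), the objects $E_1[1],\ldots,E_s[1],E_{s+1},\ldots,E_m$ lie in $\cb_\beta$ for a suitable $\beta\in\Q$. For $i\le s<j$, we have $\Hom(E_i[1],E_j)=0$ for degree reasons and $\Hom(E_j,E_i[1])=0$ since the collection is exceptional. Together with (ii) and exceptionality, this shows that these objects form a semibrick. They generate an admissible subcategory, so the assertion follows from Theorem~\ref{quotient}(b).
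\end{proof}

\section{Proof of main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{quotient}}

Let $\cf$ be the torsion-free class corresponding to $\cp$. An object of $\ch$ lies in $\cp$ if and only if it has a finite filtration whose factors are quotients of members of $\cl$. Indeed, the objects with such a filtration are closed under quotients and extensions.

\begin{lemma}\label{epi}
Let $P\in\cp$ and $L\in\cl$. Every non-zero morphism $f\colon P\to L$ is an epimorphism in $\ch$ whose kernel lies in $\cp$.
\end{lemma}

\begin{proof}
We use induction on the length of a filtration as above. Take an exact sequence $0\to P'\to P\to P''\to0$, where $P'$ is a quotient of some $L'\in\cl$ and $P''$ has a shorter filtration.

If $f|_{P'}\neq0$, then the composition $L'\to P'\to L$ is non-zero, hence an isomorphism by (H1). Since $L'\to P'$ is an epimorphism, $f|_{P'}$ is an isomorphism. Thus $f$ is a split epimorphism with kernel isomorphic to $P''$.

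If $f|_{P'}=0$, then $f$ induces a non-zero morphism $f''\colon P''\to L$. By induction, $f''$ is an epimorphism with kernel in $\cp$. Hence $f$ is an epimorphism, and the exact sequence $0\to P'\to\Ker f\to\Ker f''\to0$ gives $\Ker f\in\cp$.
\end{proof}

(a) Each $L\in\cl$ lies in $\cp\subset\ch^\sharp$. Let $0\to A\to L\to B\to0$ be exact in $\ch^\sharp$ with $A\neq0$. Taking cohomology with respect to $\ch$, we obtain $H^{-1}A=0$, so that $A\in\cp$, and an exact sequence
\[0\to H^{-1}B\to A\to L\to H^0B\to0\]
in $\ch$. By Lemma~\ref{epi}, we have $H^0B=0$ and $H^{-1}B\in\cp\cap\cf=0$. Thus $B=0$, and $L$ is simple.

\smallskip
(b) For the rest of this subsection, the symbols $\ct^{\le i}$, $\ct^{\ge i}$, $\tau^{\le i}$, $\tau^{\ge i}$ and $H^i$ refer to $\ch^\sharp$. Let $\cw\subset\ch^\sharp$ consist of the objects of finite length whose composition factors belong to $\cl$. By (a), it is a Serre subcategory containing $\cl$. We have
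\begin{equation}\label{describe S}
\cs=\{E\in\ct\mid H^iE\in\cw\text{ for all }i\}.
\end{equation}
Indeed, the right-hand side is a thick subcategory containing $\cl$, and it is contained in $\cs$ because the t-structure is bounded.

Let $Q\colon\ct\to\ct/\cs$ be the quotient functor. We claim that $\Hom(QA,QB)=0$ for $A\in\ct^{\le0}$ and $B\in\ct^{\ge1}$. Represent a morphism by $A\xrightarrow{f}B'\xleftarrow{s}B$, where the cone $S$ of $s$ lies in $\cs$. For $i\le0$, the object $H^iB'$ embeds into $H^iS$, and so lies in $\cw$. Hence $\tau^{\le0}B'\in\cs$ by \eqref{describe S}. Since $f$ factors through $\tau^{\le0}B'$, we have $Qf=0$, as claimed.

The essential images of $\ct^{\le0}$ and $\ct^{\ge1}$ are closed under $[1]$ and $[-1]$ respectively, and the images of the truncation triangles decompose every object of $\ct/\cs$. Together with the claim, this shows that they define a t-structure. It is bounded and $Q$ is t-exact by construction.

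\smallskip
(c) We use \cite[Theorem 1.1]{IY}, which reads as follows. Let $\cx$ and $\cy$ be subcategories of $\cs$, closed under direct summands, such that
\[\Hom(\cx,\cy)=0,\qquad\cs=\cx*\cy,\qquad\ct=\cx*\cx^\perp={}^\perp\cy*\cy.\]
Put $\cz=\cx^\perp\cap{}^\perp(\cy[1])$. Then $Q$ induces an equivalence to $\ct/\cs$ from the quotient of $\cz$ by the ideal of morphisms factoring through $\cx[1]\cap\cy$.

Take $\cx=\cs\cap\ct^{\le0}$ and $\cy=\cs\cap\ct^{\ge1}$. Then $\cs=\cx*\cy$ by \eqref{describe S}. Since $\cs$ is admissible, we have $\ct=\cx*\cy*\cs^\perp\subset\cx*\cx^\perp$, and dually $\ct={}^\perp\cy*\cy$. As $\cx[1]\cap\cy=0$, the functor $Q\colon\cz\to\ct/\cs$ is an equivalence.

Let $E\in\cz$ be such that $QE$ lies in the heart. By t-exactness, $\tau^{\le-1}E$ and $\tau^{\ge1}E$ lie in $\cs$, hence in $\cx$ and $\cy[1]$ respectively. Therefore the canonical morphisms $\tau^{\le-1}E\to E\to\tau^{\ge1}E$ are zero, which forces $E\in\ch^\sharp$. Thus the heart is equivalent to $\cz\cap\ch^\sharp$. Finally, an object $E\in\ch^\sharp$ lies in $\cz$ if and only if $\Hom(\cw,E)=0=\Hom(E,\cw)$, and it is enough to test this on $\cl$.
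\qed

\subsection{Proof of Theorem \ref{hearts}}

Both hearts come from the following version of the usual slope tilting construction (cf.\ \cite{PT,BLMNPS}). Let $\ca$ be a noetherian heart, and let $R,D\colon K_0(\ca)\to\frac1N\Z$ be homomorphisms, for some $N\ge1$, satisfying the following condition.
\begin{itemize}
\item[(W)] Every $E\in\ca$ satisfies $R(E)\ge0$, and $R(E)=0$ implies $D(E)\ge0$.
\end{itemize}
We define
\begin{align*}
\ca^0&:=\{E\in\ca\mid R(E)=D(E)=0\},\\
\cp&:=\{E\in\ca\mid\text{every quotient $G$ of $E$ satisfies $R(G)=0$ or $D(G)>0$}\},\\
\cf&:=\{E\in\ca\mid\text{every subobject $0\neq G\subset E$ satisfies $R(G)>0\ge D(G)$}\}.
\end{align*}
Note that $\cp$ contains every object $E$ with $R(E)=0$.

\begin{lemma}\label{tilt}
Assume {\rm(W)}.
\begin{itemize}
\item[(a)] $(\cp,\cf)$ is a torsion pair in $\ca$.
\item[(b)] Every object $E$ of the tilt $\ca^\sharp$ satisfies $D(E)\ge0$. If $D(E)=0$, then $H^0E\in\ca^0$ and $D(H^{-1}E)=0$.
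\item[(c)] Suppose that every chain $F_0\subset F_1\subset\cdots$ of objects of $\cf$ with all $F_{i+1}/F_i\in\ca^0$ is stationary. Then $\ca^\sharp$ is noetherian.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Considering images, we see that $\Hom(\cp,\cf)=0$. The class $\cp$ is closed under quotients, and under extensions by (W), so it is a torsion class. It remains to show that an object $E$ without non-zero subobjects in $\cp$ lies in $\cf$. Every non-zero subobject of $E$ has $R>0$. Suppose that some subobject $A$ has $D(A)>0$, and choose one with $R(A)$ minimal. As $A\notin\cp$, it has a quotient $G$ with $R(G)>0\ge D(G)$. The kernel of $A\to G$ contradicts the minimality.

(b) We have $D(E)=D(H^0E)-D(H^{-1}E)$ with $D(H^0E)\ge0\ge D(H^{-1}E)$. Moreover, an object of $\cp$ with $D=0$ has $R=0$.

(c) Let $E_0\to E_1\to\cdots$ be epimorphisms in $\ca^\sharp$, and let $K_i$ be the kernel of $E_i\to E_{i+1}$. By (b), the numbers $D(E_i)\in\frac1N\Z$ are non-negative and non-increasing. The maps $H^0E_i\to H^0E_{i+1}$ are epimorphisms in the noetherian category $\ca$. After dropping finitely many terms, we may therefore assume that $D(K_i)=0$ and that these maps are isomorphisms for all $i$. Then we have exact sequences
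\[0\to H^{-1}K_i\to H^{-1}E_i\to H^{-1}E_{i+1}\to H^0K_i\to0\]
with $H^0K_i\in\ca^0$. They give $R(H^{-1}E_{i+1})=R(H^{-1}E_i)-R(H^{-1}K_i)$, so $R(H^{-1}K_i)=0$ for $i\gg0$. Since $H^{-1}K_i\in\cf$, this means $H^{-1}K_i=0$. From then on, the objects $H^{-1}E_i$ form a chain as in the hypothesis. Hence $H^0K_i=0$, and so $K_i=0$, for $i\gg0$.
\end{proof}

Now assume (X0). We denote by $\coh_{\ge e}X$ the category of coherent sheaves supported in codimension at least $e$, and put
\[h:=H^n,\qquad r(E):=H^n\cdot\chern_0E,\qquad c(E):=H^{n-1}\cdot\chern_1E.\]

\begin{proof}[Proof of Theorem \ref{hearts}(a)]
We apply Lemma~\ref{tilt} to $\ca=\coh X$, $R=r$ and $D=c-\beta r$. Condition (W) holds and $\ca^0=\coh_{\ge2}X$. The class $\cf$ consists of the torsion-free sheaves all of whose Harder--Narasimhan slopes are at most $\beta$. The class $\cp$ consists of the sheaves all of whose quotients of positive rank have slope greater than $\beta$. In a chain as in Lemma~\ref{tilt}(c), all terms are torsion-free and have the same reflexive hull, so the chain is stationary. Thus the tilt $\cb_\beta$ has the required properties.
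\end{proof}

From now on, let $n\ge3$ and $\cb:=\cb_0$. Let $(\cp_1,\cf_1)$ be the torsion pair in $\coh X$ defining $\cb$, and let $\ch^i$ denote cohomology sheaves. We put
\[d(E):=H^{n-2}\cdot\chern_2E,\qquad D(E):=d(E)-\tfrac18r(E).\]
In particular $D(\co(\pm1))=\frac h2-\frac h8$. The Bogomolov inequality \cite[Theorem 7.3.1]{HL} and the Hodge index theorem give
\[2\,r(G)\,d(G)\le c(G)^2\]
for every semistable torsion-free sheaf $G$. We use this in the following form.

\begin{lemma}\label{bogomolov}
Let $G\neq0$ be a torsion-free sheaf whose Harder--Narasimhan slopes all lie in $[0,1]$, or all lie in $[-1,0]$. Then $D(G)\le\frac12|c(G)|-\frac h8$.
\end{lemma}

\begin{proof}
Each Harder--Narasimhan factor $G'$ satisfies $d(G')\le\frac12|\mu(G')|\,|c(G')|\le\frac12|c(G')|$. No two of the numbers $c(G')$ have opposite signs, so $d(G)\le\frac12|c(G)|$. Moreover $r(G)\ge h$.
\end{proof}

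\begin{lemma}\label{positivity}
The heart $\cb$ satisfies {\rm(W)} for the functions $R=c$ and $D$, and $\cb^0=\coh_{\ge3}X$.
\end{lemma}

\begin{proof}
Let $E\in\cb$. By Lemma~\ref{tilt}(b) for the first tilt, we have $c(E)\ge0$. If $c(E)=0$, the same lemma shows that $\ch^0E\in\coh_{\ge2}X$ and that $G:=\ch^{-1}E\in\cf_1$ satisfies $c(G)=0$. Thus $G$ is zero or semistable of slope $0$, and in the latter case $D(G)<0$ by Lemma~\ref{bogomolov}. On the other hand, $D(\ch^0E)=d(\ch^0E)\ge0$, with equality if and only if $\ch^0E\in\coh_{\ge3}X$. Both assertions follow from $D(E)=D(\ch^0E)-D(G)$.
\end{proof}

Let $(\cp_2,\cf_2)$ be the torsion pair in $\cb$ given by Lemma~\ref{tilt}(a), and let $\cc$ be the tilt. To show that $\cc$ is noetherian, we need a substitute for the reflexive hull.

\begin{lemma}\label{depth}
Let $F\in\cf_2$, and let $x\in X$ be a scheme-theoretic point of codimension $e$. Then $\sExt^i(F,\co)_x=0$ for all $i\ge\max\{e,2\}$.
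\end{lemma}

\begin{proof}
Let $A=\co_{X,x}$, with residue field $k$. If $e\le1$, then $(\ch^{-1}F)_x$ is free and $(\ch^0F)_x$ has projective dimension at most one, which gives the assertion.

Let $e\ge2$, and let $Z$ be the closure of $x$ with its reduced structure. Each $\co_Z(-m)$ lies in $\cb$ and has $c=0$, so it lies in $\cp_2$. Hence
\[\Hom(\co_Z(-m),F[j])=0\qquad\text{for all $m$ and all $j\le0$.}\]
Put $K=\mathbf{R}\mathcal{H}om(\co_Z,F)$. If $K\neq0$ and $j$ is minimal with $\ch^jK\neq0$, then
\[\Hom(\co_Z(-m),F[j])=H^0(X,(\ch^jK)(m))\neq0\qquad\text{for }m\gg0.\]
Therefore $K$ has cohomology only in positive degrees. Since $A$ is regular of dimension $e$, we have
\[K_x\simeq\mathbf{R}\!\Hom_A(k,A)\otimes^{\mathbf{L}}_AF_x\simeq(k\otimes^{\mathbf{L}}_AF_x)[-e].\]
Thus the minimal free complex representing $F_x$ lies in degrees at least $1-e$, and its dual lies in degrees at most $e-1$.
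\end{proof}

\begin{lemma}\label{noetherian}
The heart $\cc$ is noetherian.
\end{lemma}

\begin{proof}
By Lemmas~\ref{tilt}(c) and~\ref{positivity}, it suffices to show that every chain $F_0\subset F_1\subset\cdots$ in $\cf_2$ with $F_{i+1}/F_i\in\coh_{\ge3}X$ is stationary. Suppose that one is not. Let $e\ge3$ be the least integer such that infinitely many of the non-zero factors have support of codimension exactly $e$. After dropping finitely many terms, all factors lie in $\coh_{\ge e}X$, and hence so do the objects $G_i:=F_i/F_0$.

For $M\in\coh_{\ge e}X$, let $\ell(M)<\infty$ be the sum of the lengths of the stalks of $M$ at the points of codimension $e$. By the choice of $e$, the numbers $\ell(G_i)$ are unbounded. The triangle $F_0\to F_i\to G_i\to F_0[1]$ gives an exact sequence
\[\sExt^{e-1}(F_0,\co)\to\sExt^e(G_i,\co)\to\sExt^e(F_i,\co).\]
Since $e-1\ge2$, Lemma~\ref{depth} shows that the left term lies in $\coh_{\ge e}X$ and that the right term vanishes at all points of codimension $e$. At such a point, $\sExt^e(G_i,\co)$ and $G_i$ have the same length by local duality. Hence $\ell(G_i)\le\ell(\sExt^{e-1}(F_0,\co))$ for all $i$, a contradiction.
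\end{proof}

It remains to locate the three line bundles.

\begin{lemma}\label{line bundles}
We have $\co(1)\in\cp_2$, $\co[1]\in\cp_2$ and $\co(-1)[1]\in\cf_2$.
\end{lemma}

\begin{proof}
All three objects lie in $\cb$. Since $c(\co[1])=0$, we have $\co[1]\in\cp_2$.

Let $0\to A\to\co(1)\to B\to0$ be exact in $\cb$. If $A=0$, then $D(B)>0$. Otherwise $A$ is a non-zero sheaf in $\cp_1$, and there is an exact sequence of sheaves
\[0\to\ch^{-1}B\to A\to\co(1)\]
with $\ch^{-1}B\in\cf_1$. Hence $A$ is torsion-free and its Harder--Narasimhan slopes are at most $1$. They are positive since $A\in\cp_1$. By Lemma~\ref{bogomolov},
\[D(B)=\tfrac h2-\tfrac h8-D(A)\ge\tfrac12\bigl(h-c(A)\bigr)=\tfrac12c(B).\]
Thus $c(B)=0$ or $D(B)>0$, and $\co(1)\in\cp_2$.

Now let $0\to A\to\co(-1)[1]\to B\to0$ be exact in $\cb$ with $A\neq0$. Then $B=G[1]$ for some $G\in\cf_1$, and there is an exact sequence of sheaves
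\[0\to\ch^{-1}A\to\co(-1)\xrightarrow{u}G\to\ch^0A\to0.\]
If $u=0$, then $G\in\cf_1\cap\cp_1=0$. So $A=\co(-1)[1]$, which satisfies $c(A)>0>D(A)$.

If $u\neq0$, then $u$ is injective since $G$ is torsion-free, and $A$ is a sheaf in $\cp_1$. The last Harder--Narasimhan quotient of $G$ has slope at least $-1$. Otherwise it would receive no non-zero morphism from $\co(-1)$, and would be a quotient of $A$ of negative slope. Thus all slopes of $G$ lie in $[-1,0]$, and $|c(G)|=h-c(A)$. By Lemma~\ref{bogomolov},
\[D(A)=D(G)-\bigl(\tfrac h2-\tfrac h8\bigr)\le-\tfrac12c(A)\le0.\]
Finally, if $c(A)=0$, then $A\in\coh_{\ge2}X$ and so $\Hom(A,\co(-1)[1])=\Ext^1(A,\co(-1))=0$, a contradiction. Hence $c(A)>0$, and $\co(-1)[1]\in\cf_2$.
\end{proof}

The heart $\cc$ contains $\cp_2$ and $\cf_2[1]$. Therefore Lemmas~\ref{noetherian} and~\ref{line bundles} prove Theorem~\ref{hearts}(b).
\qed

\begin{thebibliography}{99}

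\bibitem{AHL} L. Angeleri H\"ugel, I. Herzog and R. Laking, \emph{Simples in a cotilting heart}, Math. Z. \textbf{307} (2024).

\bibitem{AGH} B. Antieau, D. Gepner and J. Heller, \emph{K-theoretic obstructions to bounded t-structures}, Invent. Math. \textbf{216} (2019).

\bibitem{Asai} S. Asai, \emph{Semibricks}, Int. Math. Res. Not. (2020).

\bibitem{BCZ} E. Barnard, A. Carroll and S. Zhu, \emph{Minimal inclusions of torsion classes}, Algebr. Comb. \textbf{2} (2019).

\bibitem{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{133} (2021).

\bibitem{BLMS} A. Bayer, M. Lahoz, E. Macr\`i and P. Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023).

\bibitem{BMT} A. Bayer, E. Macr\`i and Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014).

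\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BMMS} M. Bernardara, E. Macr\`i, S. Mehrotra and P. Stellari, \emph{A categorical invariant for cubic threefolds}, Adv. Math. \textbf{229} (2012).

\bibitem{Bridgeland} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008).

\bibitem{HRS} D. Happel, I. Reiten and S. O. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. \textbf{120} (1996).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{IY} O. Iyama and D. Yang, \emph{Quotients of triangulated categories and equivalences of Buchweitz, Orlov and Amiot--Guo--Keller}, Amer. J. Math. \textbf{142} (2020).

\bibitem{Kapranov} M. Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. \textbf{92} (1988).

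\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973).

\bibitem{Li} C. Li, \emph{Existence of stability conditions on every projective manifold}, preprint, 2026.

\bibitem{Liu} P. Liu, \emph{Stability conditions and moduli spaces on the Kuznetsov component of cubic fivefolds}, preprint, 2025.

\bibitem{Orlov} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in: Algebra, arithmetic, and geometry, Vol. II, Progr. Math. \textbf{270}, Birkh\"auser, 2009.

\bibitem{PPZ} A. Perry, L. Pertusi and X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. \textbf{26} (2022).

\bibitem{PS} L. Pertusi and P. Stellari, \emph{Categorical Torelli theorems: results and open problems}, Rend. Circ. Mat. Palermo (2) \textbf{72} (2023).

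\bibitem{PT} D. Piyaratne and Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. \textbf{747} (2019).

\end{thebibliography}

\end{document}
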